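\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{claim}{Claim}
\newenvironment{inproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\title{Partitioning two matroids into common independent sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if each of two matroids on the same ground set can be covered by $\Delta$ independent sets, then the ground set can be partitioned into $\Delta+O(\sqrt{\Delta})$ sets which are independent in both. This settles the asymptotic form of the conjecture of Aharoni and Berger that $\Delta+1$ sets suffice, and improves their bound $2\Delta$. The error term depends neither on the size of the ground set nor on the ranks.
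\end{abstract}

\section{Introduction}\label{sec:intro}

All matroids in this paper are finite. The ground set and the rank function of a matroid $M$ are written $E(M)$ and $r_M$. For $X\subseteq E(M)$, the restriction to $X$ is $M|X$ and the matroid obtained by contracting $X$ is $M/X$. We write $[n]$ for $\{1,\ldots,n\}$.

The {\em covering number} $\chi(M)$ of a loopless matroid $M$ is the least number of independent sets with union $E(M)$. For loopless matroids $M$ and $N$ on a common ground set $E$, we let $\chi(M\cap N)$ be the least number of parts in a partition of $E$ into sets that are independent in both $M$ and $N$. Clearly, $\chi(M\cap N)\geq\max(\chi(M),\chi(N))$.

K\H{o}nig's edge-coloring theorem says that equality holds for two partition matroids. It fails in general. If $M$ is the cycle matroid of $K_4$ and $N$ is the partition matroid given by the three perfect matchings, both covering numbers are $2$, while $\chi(M\cap N)=3$. B\'erczi and Schwarcz~\cite{bib:BS} showed that it is even hard to decide whether equality holds. Aharoni and Berger conjectured that the gap never exceeds one (see~\cite{bib:AB,bib:ABZ}).

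\begin{conjecture}\label{conj:AB}
If $M$ and $N$ are matroids on the same ground set with $\chi(M),\chi(N)\leq\Delta$, then $\chi(M\cap N)\leq\Delta+1$.
\end{conjecture}

The case $\Delta=2$ was proved by Aharoni, Berger and Ziv~\cite{bib:ABZ}. For general $\Delta$, the following bound was obtained in~\cite{bib:AB} by topological methods.

\begin{theorem}\label{thm:AB}
If $M$ and $N$ are matroids on the same ground set with $\chi(M),\chi(N)\leq\Delta$, then $\chi(M\cap N)\leq2\Delta$.
\end{theorem}

Berger and Guo~\cite{bib:BG} sharpened this to $\chi(M\cap N)\leq\chi(M)+\chi(N)$, which is still $2\Delta$ when both covering numbers equal $\Delta$. Recently, Arndt, Moseley, Pruhs, Swamy and Zlatin~\cite{bib:AMPSZ} obtained $(1+\varepsilon)\Delta$ by randomized rounding, provided that $\Delta$ is large compared to $\log|E|$. To our knowledge, the factor $2$ had not been lowered without such a condition.

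We prove in Section~\ref{sec:main} that Conjecture~\ref{conj:AB} holds asymptotically for all pairs of matroids.

\begin{theorem}\label{thm:main}
If $M$ and $N$ are matroids on the same ground set with $\chi(M),\chi(N)\leq\Delta$, then
\[\chi(M\cap N)\leq\Delta+2\cdot10^5\sqrt{\Delta}.\]
\end{theorem}

The leading term cannot be improved. We did not try to optimize the constant in the second term, and the exact statement of Conjecture~\ref{conj:AB} remains open.

Theorem~\ref{thm:main} is of interest already when $N$ is a partition matroid. For instance, consider an edge-colored multigraph of arboricity at most $\Delta$ in which no color appears more than $\Delta$ times. By the theorem, it can be edge-partitioned into $\Delta+O(\sqrt\Delta)$ rainbow forests, however many vertices it has. Another special case concerns Rota's basis conjecture~\cite{bib:HR}, which states that $n$ parts suffice in the next corollary.

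\begin{corollary}\label{cor:rota}
Let $B_1,\ldots,B_n$ be disjoint bases of a matroid of rank $n$. Then their union can be partitioned into at most $n+2\cdot10^5\sqrt n$ independent sets, each containing at most one element of every $B_i$.
\end{corollary}

The bound $(1+o(1))n$ for this problem is due to Montgomery and Sauermann~\cite{bib:MS}.

Our approach resembles the way Klimo\v{s}ov\'a and Thomass\'e~\cite{bib:KT} edge-partition $3$-edge-connected graphs into paths. They repeatedly cut the graph in two and contract one side. That side is left with a bounded number of half-edges, and it can absorb whatever is later decided about them. We do something similar with a matroid. While rounding a fractional solution, we repeatedly cut the matroid into a restriction $M|X$ and a contraction $M/X$. As soon as a piece contains few undecided elements, we set it aside, and it absorbs all later decisions at a small price. Crucially, the prices paid by different pieces do not add up. This replaces the union bound of a randomized argument, and it is the reason why $|E|$ does not appear in Theorem~\ref{thm:main}.

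Cutting matroids along tight sets during a rounding is the iterative refinement of Linhares, Olver, Swamy and Zenklusen~\cite{bib:LOSZ}. Releasing a constraint with few undecided variables goes back to Beck and Fiala~\cite{bib:BF}.

Three obstacles have to be dealt with. The first is that any absorbing step makes an additive error. Such an error is harmless for a set of large covering number, but not for a set which has to be independent. We therefore proceed by small bites, in the spirit of the R\"odl nibble~\cite{bib:rodl}. In each bite we construct many sets without any error, and the unused elements absorb a single error for all of them together.

The second obstacle is that a fractional solution for two matroids may be very rigid. Its undecided elements can form long alternating paths, each of which has only one degree of freedom. We cut these paths at the cost of one element per cut, as Chekuri, Vondr\'ak and Zenklusen do in their randomized rounding scheme~\cite{bib:CVZ}. Since we have no concentration inequality to spread the lost elements, we only reserve a {\em zone} of $\ell$ consecutive elements for each cut. The positions of all cuts are chosen together at the end.

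The third obstacle is that the sets of one bite must be disjoint, so each of them needs a private supply of elements. Finding these supplies is a coarser instance of the problem itself, and we solve it by induction.

Section~\ref{sec:sparse} introduces sparse vectors and splittings of matroids. The absorbing argument is carried out in Section~\ref{sec:absorb}, in a form which we use three times. Zones are defined in Section~\ref{sec:config}, and in Section~\ref{sec:core} we prove the key lemma, which performs one bite. The induction is given in Section~\ref{sec:main}.

\section{Sparse vectors and splittings}\label{sec:sparse}

For a vector $y$ and a set $X$ of its coordinates, we write $y(X)=\sum_{e\in X}y(e)$. The characteristic vector of $X$ is $\one_X$, and $\one$ is the all-one vector.

Let $M$ be a matroid, possibly with loops, and let $a\geq0$ be real. A nonnegative vector $y$, defined at least on $E(M)$, is {\em $a$-sparse in $M$} if
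\[y(X)\leq a\,r_M(X)\qquad\text{for every }X\subseteq E(M).\]
A set $X$ for which equality holds is {\em tight}. The vector $y$ and the number $a$ to which this refers will be clear from the context. A set is {\em $a$-sparse} if its characteristic vector is. Thus the $1$-sparse sets are exactly the independent sets.

We freely use the following two facts. A nonnegative vector bounded above by an $a$-sparse vector is $a$-sparse. If $y$ is $a$-sparse, $y'$ is $a'$-sparse and $\mu,\mu'\geq0$, then $\mu y+\mu'y'$ is $(\mu a+\mu'a')$-sparse.

Sparsity is related to the covering number by a classical theorem.

\begin{theorem}[Edmonds~\cite{bib:edmonds}]\label{thm:edmonds}
Let $\Delta$ be a positive integer. A subset of $E(M)$ is a union of $\Delta$ independent sets of $M$ if and only if it is $\Delta$-sparse in $M$.
\end{theorem}

To {\em split} a matroid $P$ along a nonempty proper subset $X$ of $E(P)$ is to replace it by the two matroids $P|X$ and $P/X$. A {\em splitting} of $M$ is a family of matroids obtained from $\{M\}$ by a (possibly empty) sequence of splits. Its members are called {\em pieces}. Their ground sets partition $E(M)$, so at most $|E(M)|$ splits can be performed. We identify a piece with its ground set when no confusion can arise.

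\begin{observation}\label{obs:split}
Let $y$ be a nonnegative vector and let $a\geq 0$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:down} If $y$ is $a$-sparse in $P$ and $X$ is tight, then $y$ is $a$-sparse in $P|X$ and in $P/X$.
\item\label{it:up} If $y$ is $a$-sparse in every piece of a splitting of $M$, then $y$ is $a$-sparse in $M$.
\end{enumerate}
\end{observation}

\begin{proof}
Part~\ref{it:down} is clear for $P|X$. For $Y\subseteq E(P)\setminus X$, we have
\[y(Y)=y(X\cup Y)-y(X)\leq a\bigl(r_P(X\cup Y)-r_P(X)\bigr)=a\,r_{P/X}(Y).\]
For part~\ref{it:up}, it suffices to consider one split. If $y$ is $a$-sparse in $P|X$ and in $P/X$, then by submodularity every $Y\subseteq E(P)$ satisfies
\[y(Y)\leq a\,r_P(X\cap Y)+a\bigl(r_P(X\cup Y)-r_P(X)\bigr)\leq a\,r_P(Y).\qedhere\]
\end{proof}

\section{Absorbing the rounding errors}\label{sec:absorb}

In this section, $M_1,\ldots,M_q$ are matroids on a common ground set $E$. We show that a rounding process can be steered so as to almost preserve sparsity in all of them, as long as its number of degrees of freedom is proportional to the number of undecided elements.

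Let $K$ be a positive integer. A {\em $K$-flexible system} is a set of {\em states} with the following structure. Every state $\sigma$ has vectors $y_1(\sigma),\ldots,y_q(\sigma)\in[0,1]^E$, a set $A(\sigma)\subseteq E$ of {\em active} elements, and a {\em height} $h(\sigma)$ in a fixed well-ordered set. If $A(\sigma)=\emptyset$, the state is {\em final}. Otherwise, there are a real vector space $D$ with
\[\dim D\geq|A(\sigma)|/K\]
and linear maps $T_1,\ldots,T_q:D\to\RR^E$ whose values vanish outside $A(\sigma)$, with the following property. For every nonzero $d\in D$, there exist $\lambda^*>0$ and states $\sigma_\lambda$, $0\leq\lambda\leq\lambda^*$, such that
\begin{enumerate}[label=(\roman*)]
\item\label{it:lin} $y_j(\sigma_\lambda)=y_j(\sigma)+\lambda T_jd$ for every $j\in[q]$,
\item\label{it:act} $A(\sigma_\lambda)\subseteq A(\sigma)$ and $h(\sigma_\lambda)\leq h(\sigma)$, and
\item\label{it:prog} $h(\sigma_{\lambda^*})<h(\sigma)$.
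\end{enumerate}

Note that a zero coordinate never moves. Indeed, if $y_j(\sigma)$ vanishes at $e$, then applying~\ref{it:lin} to both $d$ and $-d$ shows that $T_jd$ vanishes at $e$.

\begin{lemma}\label{lem:absorb}
Let $\sigma$ be a state of a $K$-flexible system such that $y_j(\sigma)$ is $a_j$-sparse in $M_j$ for every $j\in[q]$. Then there is a final state $\sigma'$ such that $y_j(\sigma')$ is $(a_j+qK)$-sparse in $M_j$ for every $j\in[q]$.
\end{lemma}

\begin{proof}
We maintain a current state, with vectors $y_j$ and active set $A$, and a splitting of each $M_j$. Every piece is either {\em open} or {\em closed}, and $y_j$ is kept $a_j$-sparse in all open pieces of $M_j$. We start with the state $\sigma$ and with each $M_j$ as a single open piece. A round consists of three steps.
\begin{enumerate}
\item As long as an open piece has a nonempty proper tight subset, split it along this subset into two open pieces. This is allowed by Observation~\ref{obs:split}\ref{it:down}.
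\item Close every open piece which contains at most $qK$ active elements. If $A=\emptyset$, all pieces are now closed and we stop.
\item Otherwise, each $M_j$ has fewer than $|A|/(qK)$ open pieces. Hence the total number of open pieces is less than $|A|/K\leq\dim D$. Choose a nonzero $d\in D$ such that $(T_jd)(P)=0$ for every $j$ and every open piece $P$ of $M_j$. Move in the direction $d$, taking the largest $\lambda\leq\lambda^*$ for which every $y_j$ remains $a_j$-sparse in the open pieces of $M_j$.
\end{enumerate}

If $\lambda=\lambda^*$ in the third step, the height decreases. If $\lambda<\lambda^*$, then for some $j$, an open piece of $M_j$ has a subset $X$ which is now tight and satisfies $(T_jd)(X)>0$. This $X$ is neither empty nor the whole piece, so the next round begins with a split. There are at most $q|E|$ splits in total and the height never increases. Therefore the process stops, in a final state $\sigma'$.

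Let $P$ be a piece of the last splitting of $M_j$ and let $X\subseteq P$. When $P$ was closed, we had $y_j(X)\leq a_jr_P(X)$. If $r_P(X)=0$, then $y_j$ vanished on $X$ at that time, and it still does. Suppose that $r_P(X)\geq1$. Since active sets only shrink, at most $qK$ coordinates in $P$ have changed after $P$ was closed, each by at most one. Thus
\[y_j(\sigma')(X)\leq a_jr_P(X)+qK\leq(a_j+qK)\,r_P(X).\]
The lemma now follows from Observation~\ref{obs:split}\ref{it:up}.
\end{proof}

The simplest flexible systems come from separate choices, each affecting few elements.

\begin{corollary}\label{cor:choice}
Let $E$ be partitioned into {\em blocks} of size at most $K$. Suppose that every block $B$ has a finite set of {\em options} with a probability distribution, and that an option specifies the restrictions to $B$ of vectors $y_1,\ldots,y_q\in[0,1]^E$. If the expectation of $y_j$ is $a_j$-sparse in $M_j$ for every $j$, then one can choose an option for each block so that $y_j$ is $(a_j+qK)$-sparse in $M_j$ for every $j$.
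\end{corollary}

\begin{proof}
A state assigns a probability distribution to each block. Its vectors are the expectations, and its height is the number of options with positive probability. The active elements are those of the blocks with at least two such options. Let $D$ consist of the real weightings of the options with positive probability which sum to zero on each block. Every block with active elements contributes at least one to $\dim D$. Given a nonzero $d\in D$, we add $\lambda d$ to the probabilities until one more of them vanishes. This defines a $K$-flexible system, whose final states are the choices of one option per block. We conclude by Lemma~\ref{lem:absorb}.
\end{proof}

\section{Configurations}\label{sec:config}

We now build a flexible system which respects a family of matroid constraints exactly. Throughout this section, $M$ and $N$ are matroids on $E$, the sets $E_1,\ldots,E_g\subseteq E$ are disjoint and nonempty, and $k$ and $\ell$ are positive integers.

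A {\em zone} is a sequence $e_0,e_1,\ldots,e_{\ell+1}$ of distinct elements of $E$. The elements $e_0$ and $e_{\ell+1}$ are its {\em ends} and the other $\ell$ elements form its {\em interior}. A {\em configuration} consists of
\begin{itemize}
\item a family of zones with pairwise disjoint interiors, such that the union $Z$ of the interiors contains no end of a zone,
\item a vector $x\in[0,1]^{E\setminus Z}$ of {\em values}, vanishing outside $E_1\cup\dots\cup E_g$, and
\item a splitting of $M|E_i$ and a splitting of $N|E_i$ for every $i\in[g]$, each piece being declared either {\em live} or {\em retired}.
\end{itemize}
We denote by $\PP$ the family of pieces coming from $M$ and by $\QQ$ the family of pieces coming from $N$. Members of $\PP$ and $\QQ$ are regarded as distinct, so every element of $E_1\cup\dots\cup E_g$ lies in exactly two pieces. We require the following.
\begin{enumerate}[label=(C\arabic*)]
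\item\label{c:live} Every live piece is disjoint from $Z$, and $x$ is $k$-sparse in it.
\item\label{c:ret} There is one retired piece for each zone $e_0,\ldots,e_{\ell+1}$ and each $i\in\{0,\ldots,\ell\}$. These pieces are distinct, and no other piece is retired. The piece for $i$ contains $e_i$ and $e_{i+1}$. Its other elements lie outside $Z$ and have value $0$ or $1$. Those of value $1$, together with either one of $e_i$ and $e_{i+1}$, form a set which is $k$-sparse in the piece.
\end{enumerate}

An element of $E\setminus Z$ is {\em fractional} if its value is neither $0$ nor $1$. Let $F$ be the set of fractional elements. An element is {\em active} if it is fractional, or if it lies in the interior of a zone with a fractional end. The {\em height} of the configuration is the triple
\[\bigl(|F|,\ \ 2|E|-|\PP|-|\QQ|,\ \ \text{number of live pieces which are not tight}\bigr)\]
of nonnegative integers. Heights are compared lexicographically.

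The interior of a zone $e_0,\ldots,e_{\ell+1}$ inherits values from its ends. For a {\em position} $p\in[\ell]$, we define the {\em pattern} $x^p$ on $e_1,\ldots,e_\ell$ by
\[
x^p(e_i)=\begin{cases}
x(e_0)&\text{if $i\leq p$ and $i$ is even,}\\
1-x(e_0)&\text{if $i\leq p$ and $i$ is odd,}\\
x(e_{\ell+1})&\text{if $i>p$ and $\ell+1-i$ is even,}\\
1-x(e_{\ell+1})&\text{if $i>p$ and $\ell+1-i$ is odd.}
\end{cases}
\]
So the values alternate starting from each end, and any two consecutive elements of the zone have sum one, except possibly $e_p$ and $e_{p+1}$. We extend $x$ to a vector $\bar x\in[0,1]^E$ by letting $\bar x$ be the average of $x^1,\ldots,x^\ell$ on the interior of each zone.

The values on a tight live piece sum to an integer. Hence such a piece cannot contain exactly one fractional element. If it contains exactly two, we call it a {\em link}, and the values of these two elements sum to one. Consider the multigraph with vertex set $F$ which has, for every link, an edge joining its two fractional elements. It has maximum degree at most two. Its components, called {\em threads}, are paths (possibly with a single vertex) and cycles (possibly of length two).

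We use two operations on configurations.
\begin{description}
\item[Splitting.] If a live piece has a nonempty proper tight subset, split it along this subset into two live pieces.
\item[Cutting.] If a thread contains a path $e_0,\ldots,e_{\ell+1}$ on $\ell+2$ vertices, make this path a new zone, retire its $\ell+1$ links, and forget the values of $e_1,\ldots,e_\ell$.
\end{description}

\begin{observation}\label{obs:ops}
Each of the two operations yields a configuration of smaller height, with the same vector $\bar x$ and the same active elements.
\end{observation}

\begin{proof}
For splitting, this follows from Observation~\ref{obs:split}\ref{it:down}.

Consider a cutting. For $i\in[\ell]$, both pieces containing $e_i$ are among the links being retired. So $e_i$ lies neither in a piece that stays live nor in a previously retired piece. In particular, it is not an end of an older zone. Thus~\ref{c:live} holds, and~\ref{c:ret} holds for the older zones.

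Let $P$ be a newly retired link, let $J$ be the set of its elements of value $1$, and let $e$ be one of its two formerly fractional elements. Using the values before the operation and the integrality of $k$, we get
\[|X\cap(J\cup\{e\})|\leq\lceil x(X)\rceil\leq k\,r_P(X)\qquad\text{for every }X\subseteq P.\]
This proves~\ref{c:ret} for the new zone.

Since $x(e_i)+x(e_{i+1})=1$ for $0\leq i\leq\ell$, every pattern of the new zone reproduces the forgotten values, so $\bar x$ is unchanged. The ends of the new zone are fractional, so its interior stays active. Finally, $|F|$ decreases.
\end{proof}

A configuration is {\em reduced} if neither operation applies. By Observation~\ref{obs:ops}, applying the operations as long as possible turns any configuration into a reduced one.

\begin{lemma}\label{lem:flexible}
The reduced configurations, with the vectors $y_1=y_2=\one-\bar x$, form a $12\ell$-flexible system.
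\end{lemma}

\begin{proof}
Consider a reduced configuration whose set $A$ of active elements is nonempty. Let
\[D=\{d\in\RR^F:\ d(P\cap F)=0\text{ for every tight live piece }P\}.\]

\begin{claim}
We have $|A|\leq12\ell\dim D$.
\end{claim}

\begin{inproof}
Suppose that $s$ threads are paths and $c$ threads are cycles. Let $\tau$ be the number of tight live pieces which meet $F$. There are $2|F|$ pairs $(e,P)$ such that $P$ is a piece and $e\in P\cap F$. Call such a pair a {\em stub} if $P$ is not a link. A path gives two stubs and a cycle gives none, so there are $2s$ stubs.

We compute $2|F|-2\tau$ piece by piece. A link contributes zero. A tight live piece with $n\geq3$ fractional elements has $n$ stubs and contributes $n-2\geq n/3$. Any other piece contributes its number of stubs. Therefore $|F|-\tau\geq s/3$.

Along a cycle, the links belong alternately to $\PP$ and to $\QQ$. The equations for its links in $\PP$ have the same sum as the equations for its links in $\QQ$, so one of them is redundant. Different cycles have no link in common, and hence
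\[\dim D\geq|F|-\tau+c\geq(s+c)/3.\]

As no cutting is possible, every thread has at most $\ell+1$ vertices. A zone with a fractional end gives a stub, formed by this end and a retired piece of the zone. So there are at most $2s$ such zones. It follows that
\[|A|\leq(\ell+1)(s+c)+2s\ell\leq4\ell(s+c)\leq12\ell\dim D.\qedhere\]
\end{inproof}

Let $d\in D$ be nonzero and replace $x$ by $x+\lambda d$ on $F$. Since patterns are affine functions of the values of the ends, $\one-\bar x$ changes by $\lambda Td$ for a linear map $T$ whose values vanish outside $A$. Let $\lambda^*>0$ be the first moment at which an element of $F$ reaches the value $0$ or $1$, or a subset of a live piece which was not tight becomes tight. As no splitting is possible, the only nonempty subsets of live pieces which are tight for $\lambda=0$ are whole pieces. These stay tight by the definition of $D$. Thus we have a configuration for every $\lambda\in[0,\lambda^*]$, and neither its height nor its active set has grown.

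For $\lambda<\lambda^*$, the fractional elements and the tight sets are unchanged. So the configuration is reduced, and we take it as $\sigma_\lambda$. For $\lambda=\lambda^*$, we let $\sigma_{\lambda^*}$ be obtained by reducing the configuration. At this moment $F$ has become smaller, or a whole live piece has become tight, or a splitting has become possible. In each case $\sigma_{\lambda^*}$ has smaller height than the original configuration.
\end{proof}

\section{Proof of a key lemma}\label{sec:core}

From now on, $M$ and $N$ are matroids on $E$, and {\em $a$-sparse} with no matroid specified means $a$-sparse in both $M$ and $N$. The following lemma rounds $g$ fractional $k$-sparse sets simultaneously, with the whole error borne by the unused elements.

\begin{lemma}\label{lem:core}
Let $k$ and $\ell$ be positive integers, let $E_1,\ldots,E_g$ be disjoint subsets of $E$, and let $x\in[0,1]^E$ be a vector such that
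\begin{itemize}
\item $x$ vanishes outside $E_1\cup\dots\cup E_g$,
\item $x$ is $k$-sparse in $M|E_i$ and in $N|E_i$ for every $i\in[g]$, and
\item $\one-x$ is $a$-sparse.
\end{itemize}
Then there are $k$-sparse sets $I_i\subseteq E_i$, $i\in[g]$, such that $E\setminus(I_1\cup\dots\cup I_g)$ is $(a+2g/\ell+26\ell)$-sparse.
\end{lemma}

The proof has two stages. We first round all values outside the zones. We then choose a position in each zone and give up the element at this position.

\begin{proof}[Proof of Lemma~\ref{lem:core}]
We may assume that all the sets $E_i$ are nonempty. The vector $x$, with no zones and with the live pieces $M|E_i$ and $N|E_i$ for $i\in[g]$, is a configuration. We reduce it, which does not change $\bar x$. By Lemma~\ref{lem:flexible}, we can then apply Lemma~\ref{lem:absorb} with $q=2$, $(M_1,M_2)=(M,N)$ and $K=12\ell$. We obtain a configuration without fractional elements for which $\one-\bar x$ is $(a+24\ell)$-sparse. In the rest of the proof, $x$, $\bar x$ and $Z$ refer to this configuration. All its patterns are $0/1$-vectors.

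Given a position $p$ in each zone, define a set $I$ as follows. Outside $Z$, it consists of the elements of value $1$. In the interior of a zone, it consists of the elements $e_i$ with $x^p(e_i)=1$ and $i\neq p$. Note that $I\subseteq E_1\cup\dots\cup E_g$.

\begin{claim}
For any choice of positions, each of the sets $I\cap E_i$ is $k$-sparse.
\end{claim}

\begin{inproof}
By Observation~\ref{obs:split}\ref{it:up}, it is enough to show that $I$ is $k$-sparse in every piece. On a live piece, $\one_I$ agrees with $x$ and we use~\ref{c:live}. Next, $I$ does not contain two consecutive elements of a zone, ends included. Indeed, the only two consecutive elements which may both get the value $1$ are $e_p$ and $e_{p+1}$, and $e_p\notin I$. So $I$ is $k$-sparse in the retired pieces by~\ref{c:ret}.
\end{inproof}

\begin{claim}
The set $Z$ is $2g$-sparse.
\end{claim}

\begin{inproof}
Live pieces are disjoint from $Z$. By~\ref{c:ret}, a retired piece contains at most two elements of $Z$. Each of them belongs to a $k$-sparse set of the piece, so it is not a loop of the piece. Hence $Z$ is $2$-sparse in every piece. By Observation~\ref{obs:split}\ref{it:up}, each of the $g$ sets $Z\cap E_i$ is $2$-sparse, and their union is $Z$.
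\end{inproof}

If the position in each zone is uniformly distributed, then the expectation of $\one_{E\setminus I}$ is at most $\one-\bar x+\frac1\ell\one_Z$. Therefore it is $(a+24\ell+2g/\ell)$-sparse. We apply Corollary~\ref{cor:choice} to $y_1=y_2=\one_{E\setminus I}$, with $q=2$ and $K=\ell$. The blocks are the interiors of the zones, with the positions as options, and the singletons outside $Z$, with one option each. This gives positions for which $E\setminus I$ is $(a+2g/\ell+26\ell)$-sparse. The sets $I_i=I\cap E_i$ are as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

For the induction, we need partitions into $k$-sparse sets for all $k$. For a positive integer $k$, a {\em $k$-decomposition} of a set $S\subseteq E$ consists of a real number $\rho\in[0,k]$ and a partition of $S$ into $g\geq0$ sets which are $k$-sparse and one set, the {\em remainder}, which is $\rho$-sparse. Empty sets are allowed. The {\em cost} of the decomposition is $gk+\rho$.

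We begin with a crude bound, which serves as the base of the induction.

\begin{lemma}\label{lem:base}
Let $k$ be a positive integer and let $\Delta\geq0$ be real. Every $\Delta$-sparse set $S$ has a $k$-decomposition of cost at most $\Delta+18\Delta/k$.
\end{lemma}

\begin{proof}
Let $t=\Delta/k$. If $t\leq1$, we take $S$ as the remainder, with $\rho=\Delta$. Assume that $t>1$.

Suppose first that $k\leq15$. By Theorems~\ref{thm:edmonds} and~\ref{thm:AB}, $S$ has a partition into $2\lceil\Delta\rceil$ sets which are $1$-sparse. We merge them in groups of $k$, and the fewer than $k$ sets left over form the remainder. The cost is $2\lceil\Delta\rceil\leq\Delta+15t+2\leq\Delta+18t$.

Suppose now that $k\geq16$. Let $I$ be a random subset of $S$ containing each element with probability $(k-4)/\Delta$. The expectation of $\one_I$ is $(k-4)$-sparse and the expectation of $\one_{S\setminus I}$ is $(\Delta-k+4)$-sparse. We apply Corollary~\ref{cor:choice} with $K=1$ and $q=4$, considering each of these two vectors in both $M|S$ and $N|S$. We get a $k$-sparse set $I$ such that $S\setminus I$ is $(\Delta-k+8)$-sparse. We repeat this with $S\setminus I$ until the sparsity parameter is at most $k$. Each step lowers the parameter by $k-8\geq k/2$, so the number $g$ of steps is at most $2t$. The cost is $gk+\Delta-g(k-8)\leq\Delta+16t$.
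\end{proof}

\begin{lemma}\label{lem:induction}
Let $C=18\cdot10^4$, let $k$ be a positive integer and let $\Delta\geq0$ be real. Every $\Delta$-sparse set $S$ has a $k$-decomposition of cost at most $\Delta+C\sqrt{\Delta/k}$.
\end{lemma}

\begin{proof}
Let $t=\Delta/k$. We use induction on $\lceil t\rceil$, for all $k$ and $S$ simultaneously. If $t\leq10^8$, then $18t\leq C\sqrt t$ and Lemma~\ref{lem:base} applies. So assume that $\sqrt t>10^4$. In particular, $C\leq18\sqrt t$.

We first find the private supplies. By the induction hypothesis with $64k$ in place of $k$, there is a partition of $S$ into $64k$-sparse sets $E_1,\ldots,E_g$ and a $\rho$-sparse set $R$, where $\rho\leq64k$ and
\begin{equation}\label{eq:coarse}
64gk+\rho\leq\Delta+C\sqrt t/8.
\end{equation}
It follows that $g\leq t/64+18t/512\leq t$.

Next, we take a bite. Let $x\in[0,1]^S$ be equal to $1/64$ on $E_1\cup\dots\cup E_g$ and to $0$ on $R$. Then $x$ is $k$-sparse in every $M|E_i$ and every $N|E_i$. Moreover, $\one_S-x=\frac{63}{64}\one_S+\frac1{64}\one_R$ is $\frac{63\Delta+\rho}{64}$-sparse. We apply Lemma~\ref{lem:core} to $M|S$ and $N|S$ with $\ell=\lceil\sqrt t\,\rceil$. Since $2g/\ell+26\ell\leq54\sqrt t$, we obtain disjoint $k$-sparse sets $I_1,\ldots,I_g$ such that $S'=S\setminus(I_1\cup\dots\cup I_g)$ is $\Delta'$-sparse, where
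\[\Delta'=\frac{63\Delta+\rho}{64}+54\sqrt t.\]

It remains to decompose $S'$. Let $t'=\Delta'/k$. As $\sqrt t>10^4>55\cdot128$, we have
\[t'\leq\frac{63}{64}t+1+54\sqrt t\leq\frac{63}{64}t+55\sqrt t\leq\frac{127}{128}t.\]
Thus $\lceil t'\rceil<\lceil t\rceil$ and $\sqrt{t'}\leq\frac{255}{256}\sqrt t$. By the induction hypothesis, $S'$ has a $k$-decomposition of cost at most $\Delta'+C\sqrt{t'}$. Adding $I_1,\ldots,I_g$ to it gives a $k$-decomposition of $S$. By~\eqref{eq:coarse}, its cost is at most
\begin{align*}
gk+\Delta'+C\sqrt{t'}
&=\frac{64gk+\rho}{64}+\frac{63}{64}\Delta+54\sqrt t+C\sqrt{t'}\\
&\leq\Delta+\left(\frac{C}{512}+54+\frac{255}{256}C\right)\sqrt t\\
&\leq\Delta+C\sqrt t,
\end{align*}
where the last inequality holds because $C/512\geq54$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\chi(M),\chi(N)\leq\Delta$, the set $E$ is $\Delta$-sparse. By Lemma~\ref{lem:induction} with $k=1$, it has a partition into $g$ sets which are $1$-sparse and a $\rho$-sparse remainder, where $\rho\leq1$ and $g+\rho\leq\Delta+18\cdot10^4\sqrt\Delta$. All these $g+1$ sets are independent in both $M$ and $N$. We may assume that $E\neq\emptyset$, so that $\Delta\geq1$. Therefore
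\[\chi(M\cap N)\leq g+1\leq\Delta+2\cdot10^5\sqrt\Delta.\qedhere\]
\end{proof}

\end{document}
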